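\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\sG}{\mathsf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SOSp}{SOSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\ch}{ch}

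\begin{document}

\title{Realizing Supergroups on the Affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Satake-type equivalence for the supergroups $\GL(n-1|n)$, $\SOSp(2n|2n-2)$ and $\SOSp(2n|2n)$, $n\geq 2$, in every characteristic other than two. Their derived categories are described by parity complexes on an affine Grassmannian, equipped with a square root of the Chern class of the determinant bundle. Modules correspond to perverse objects, and simple modules to the orbits on which this class vanishes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Schur algebra}
The Schur algebra $S(n,d)$ can be studied through generators and relations \cite{DG}, and also through geometry. Beilinson, Lusztig and MacPherson obtained its quantum analogue from pairs of flags \cite{BLM}, and Li obtained it from functions on Steinberg varieties \cite{Li}. Geometry also describes its modules. By the geometric Satake equivalence \cite{MV}, the representations of a split reductive group over any field $k$ are the equivariant perverse sheaves of $k$-vector spaces on the affine Grassmannian of the dual group. For $\GL(n)$ one recovers the modules for $S(n,d)$ by restricting supports. The variety is the same in all characteristics, and only the coefficients change.

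\subsection{The Schur superalgebra}
El Turkey and Kujawa extended the presentation of \cite{DG} to the Schur superalgebra $S(m|n,d)$, and raised the problem of finding geometric constructions for $\mathfrak{gl}(m|n)$ \cite[Section 1.4]{EK}. At the level of algebras, Yang has recently given a Lagrangian construction of the enveloping superalgebra \cite{Y}.

At the level of modules, the closest earlier results are due to Braverman, Finkelberg, Ginzburg and Travkin \cite{BFGT}, and to Braverman, Finkelberg and Travkin \cite{BFT}. They take $H\subset G$ to be $\GL_{N-1}\subset\GL_N$ or $\SO_{N-1}\subset\SO_N$, and study $H(\C[[t]])$-equivariant sheaves on the affine Grassmannian of $G$. With complex coefficients they obtain the representations of a \emph{degenerate} supergroup, in which the bracket of any two odd elements has been set to zero. Travkin and Yang extended the linear case to other ranks \cite{TY1}.

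Both \cite[Section 1.6]{BFGT} and \cite[Section 1.5]{BFT} ask whether nondegenerate supergroups have a geometric realization. The answer proposed there, following Gaiotto, concerns their quantizations. It has been proved for quantum $\mathfrak{gl}(m|n)$ at generic parameter \cite{BFT2,TY2}. These results do not describe the supergroups themselves in positive characteristic, and there the difference is large. The simple modules for a degenerate supergroup are just those for its even part, while those for $\GL(m|n)$ and the orthosymplectic supergroups involve the Mullineux bijection \cite{BK,SW}.

\subsection{Results}
We realize the nondegenerate supergroups on the spaces used in \cite{BFGT,BFT}, in every characteristic other than two. The new ingredient is to remember the first Chern class $w$ of the determinant bundle. We consider pairs
\[
(\cF,d),\qquad d:\cF\to\cF[1],\qquad d^2=w,
\]
where $\cF$ is an equivariant parity complex. Theorem~\ref{T:main} says that their homotopy category is the derived category of the supergroup. The class $w$ plays the role of the bracket of odd elements. Modules are singled out by the usual perversity conditions on stalks and costalks. Simple modules correspond to the orbits on which $w$ vanishes, a condition which depends on the characteristic.

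Two intermediate results may be useful elsewhere. Proposition~\ref{P:parity} constructs parity sheaves on all the orbits, and Theorem~\ref{T:parity} computes all morphisms between them. As applications of the main theorem we express irreducible characters through stalks in Corollary~\ref{C:characters}, and describe modules for Schur superalgebras in Corollary~\ref{C:schur}.

Several of our methods are borrowed. Homotopy categories of parity complexes, and their gluing along strata, are due to Achar and Riche \cite{AR}. Achar has used differentials which square to a multiple of a class of degree two in order to model monodromic sheaves \cite{A}. The principle that a bracket is Koszul dual to a curvature is Positselski's \cite{P}. Computing morphisms through equivariant cohomology follows \cite{BF,R}. In the linear case our parity vanishing is closely related to Mautner's result for the enhanced nilpotent cone \cite{Ma}. Our proof uses Kirwan's stratification and covers the orthogonal case as well.

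\subsection{Future directions}
We treat only the three families named in the abstract. For other ranks one expects a Whittaker condition as in \cite{TY1}. We do not construct a fusion product, so the equivalence is stated for triangulated categories with $t$-structures and not for tensor categories. Finally, we do not compute the stalks of the simple objects in positive characteristic. It would be interesting to approach them through Smith theory for loop rotation.

\section{The Equivalence}
Throughout, $k$ is an algebraically closed field of characteristic $p\neq2$, where $p=0$ is allowed. Sheaves and cohomology have coefficients in $k$ unless we say otherwise.

\subsection{The supergroups}\label{SS:supergroups}
Fix a pair of complex groups
\[
(H,G)=(\GL_{N-1},\GL_N),\ N\geq2,\qquad\text{or}\qquad (H,G)=(\SO_{N-1},\SO_N),\ N\geq4,
\]
with $H$ in the upper left corner of $G$. We call these the \emph{linear} and \emph{orthogonal} cases. Let $\sG_0=H^\vee\times G^\vee$ be the Langlands dual group over $k$, and let $V$ and $W$ be the natural modules for the two factors. In the orthogonal case one of them has a symmetric form and the other a symplectic form, so a map $a:W\to V$ has an adjoint $a^\dagger$.

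Let $M$ be the space of pairs $x=(a,b)\in\Hom(W,V)\oplus\Hom(V,W)$, subject to $b=a^\dagger$ in the orthogonal case. Put
\[
x^2=(ab,ba)\in\operatorname{Lie}\sG_0 .
\]
These data define a supergroup $\sG$ with even part $\sG_0$ and odd part $M$. In the linear case $\sG=\GL(N-1|N)$. In the orthogonal case $\sG=\SOSp(2n|2n-2)$ if $N=2n$, and $\sG=\SOSp(2n|2n)$ if $N=2n+1$.

By a \emph{$\sG$-module} we mean a rational $\sG_0$-module $E$ with an equivariant linear map $M\to\End E$, $x\mapsto x_E$, such that $x_E^2$ is the action of $x^2$. These are the rational supermodules whose parity is given by the element $(-1_V,1_W)\in\sG_0$ (cf.\ \cite{BK,SW}). Any rational supermodule is canonically the sum of such a module and the parity shift of another. We write $\Rep\sG$ for the category of finite dimensional $\sG$-modules. For a dominant weight $\nu=(\mu,\lambda)$ of $\sG_0$, the indecomposable tilting module is denoted by $T(\nu)$. Standard facts on tilting modules and good filtrations can be found in \cite{J}.

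Let $S=\bigoplus_jS^j$ be the algebra of polynomial functions on $M$. An element of $\Hom_{\sG_0}(U,U'\otimes S)$ is an equivariant polynomial family of maps $U\to U'$ indexed by $M$, and we compose such families pointwise. For each $U$ let
\[
\kappa\in\Hom_{\sG_0}(U,U\otimes S^2)
\]
be the family whose value at $x$ is the action of $x^2$. Since $[x^2,x]=0$, it commutes with every equivariant family.

\subsection{The affine Grassmannian}\label{SS:grassmannian}
Put $\cO=\C[[t]]$. The affine Grassmannian $\Gr$ of $G$ is the space of lattices $L\subset\C((t))^N$, required to be self-dual in the orthogonal case. Its base point is $L_0=\cO^N$. We work in the $H(\cO)$-equivariant bounded constructible derived category of $\Gr$, and \emph{orbit} means $H(\cO)$-orbit. We put $\Hom^j(\cF,\cF')=\Hom(\cF,\cF'[j])$ and suppress shifts when composing.

The determinant bundle has fibre
\[
\det(L/L\cap L_0)\otimes\det(L_0/L\cap L_0)^{-1}
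\]
at $L$. Let $c_1$ be its equivariant first Chern class. We set $w=-c_1$ in the linear case and $w=-c_1/2$ in the orthogonal case. Multiplication by $w$ is an element of $\Hom^2(\cF,\cF)$ which commutes with all morphisms.

By \cite{MV} we regard modules $A$ for $H^\vee$ and $B$ for $G^\vee$ as perverse sheaves on the Grassmannians of $H$ and $G$. They act on our category by convolution on the left and right. Let $\delta$ be the skyscraper sheaf at $L_0$ and put
\[
\cE(A\boxtimes B)=A\star\delta\star B .
\]
By additivity this defines $\cE$ on all tilting $\sG_0$-modules, and so on all finite dimensional modules if $p=0$. We use the following results on characteristic zero.

\begin{thm}[\cite{BFGT,BFT}]\label{T:zero}
Suppose $p=0$.
\begin{itemize}
\item[(a)] The spaces $\Hom^j(\cE(U),\cE(U'))$ and $\Hom_{\sG_0}(U,U'\otimes S^j)$ have the same dimension.
\item[(b)] The functor $\cE$ gives a bijection from simple $\sG_0$-modules to simple equivariant perverse sheaves.
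\end{itemize}
\end{thm}

Both parts are contained in the equivalences of \cite[Sections 1.5 and 4]{BFGT} and \cite[Section 2.2]{BFT}, and do not depend on which field of characteristic zero is used. Moreover, the stabilizers in $H(\cO)$ of points of $\Gr$ are connected. See \cite[Section 2.3]{BFT} for the orthogonal case and Section~\ref{SS:orbits} for the linear case. So (b) labels the orbits by dominant weights: the orbit $\OO_\nu$ is the one whose intersection complex corresponds to the simple module of highest weight $\nu$.

\subsection{Curved parity complexes}
Let $j_\OO$ be the inclusion of an orbit $\OO$. Following \cite{JMW}, a complex $\cF$ is \emph{even} if all $j_\OO^*\cF$ and $j_\OO^!\cF$ have cohomology only in even degrees, and \emph{odd} if $\cF[1]$ is even. A \emph{parity complex} is the sum of an even and an odd complex.

A \emph{curved parity complex} is a pair $X=(\cF,d)$, where $\cF$ is a parity complex and $d\in\Hom^1(\cF,\cF)$ satisfies $d^2=w$. Given two of them, the operator $f\mapsto d'f-(-1)^{|f|}fd$ on $\Hom^\bullet(\cF,\cF')$ squares to zero because $w$ is central. Taking degree zero cohomology defines a category $\cD$. It is triangulated by the usual shifts and mapping cones. In the same way we have a category $\cD(Z)$ for each locally closed finite union of orbits $Z$, and functors $j_\OO^*,j_\OO^!:\cD\to\cD(\OO)$.

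Let $Y=(\cF,d)\in\cD(\OO)$. The class $w$ acts as zero on the nonequivariant stalk cohomology of $\cF$ at a point, so $d$ makes this graded vector space into a complex. We denote the cohomology of that complex by $\cH^i(Y)$, and define
\begin{align*}
\cD^{\leq0}&=\{X\mid \cH^i(j_\OO^*X)=0\text{ for all $\OO$ and all }i>-\dim\OO\},\\
\cD^{\geq0}&=\{X\mid \cH^i(j_\OO^!X)=0\text{ for all $\OO$ and all }i<-\dim\OO\}.
\end{align*}
An object lying in both is called \emph{perverse}. An orbit $\OO$ is \emph{admissible} if $w$ restricts to zero in $H^2_{H(\cO)}(\OO;k)$.

\subsection{A geometric realization of the supergroup}
We can now state the main result.

\begin{thm}\label{T:main}
There is an equivalence of triangulated categories
\[
\Psi:\cD\longrightarrow D^b(\Rep\sG)
\]
with the following properties.
\begin{itemize}
\item[(a)] It takes $(\cD^{\leq0},\cD^{\geq0})$ to the standard $t$-structure. In particular, $\Rep\sG$ is equivalent to the category of perverse curved parity complexes.
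\item[(b)] The simple modules are in bijection with the admissible orbits. The simple object $\operatorname{IC}_\OO$ attached to $\OO$ lies in $\cD(\overline\OO)$ and restricts to $k_\OO[\dim\OO]$ on $\OO$. For each orbit $\OO'\neq\OO$, both $\cH^i(j_{\OO'}^*\operatorname{IC}_\OO)$ and $\cH^i(j_{\OO'}^!\operatorname{IC}_\OO)$ vanish for $i=-\dim\OO'$.
\end{itemize}
\end{thm}

For example, take $(H,G)=(\GL_1,\GL_2)$. The lattice $t^{-r}\cO\oplus t^{-s}\cO$ is an orbit by itself, and $H$ acts on its determinant line with weight $r$. So it is admissible exactly when $r=0$ in $k$. These points give the one dimensional modules for $\GL(1|2)$, namely the powers of the Berezinian and, if $p>0$, their twists by $p$th powers of characters of $\GL(1)$.

\subsection{Strategy and simplifications}\label{SS:strategy}
The proof has three steps. In Section~\ref{S:parity} we identify parity complexes with the equivariant $S$-modules $U\otimes S$, for $U$ tilting, in such a way that $w$ becomes $\kappa$. In Section~\ref{S:koszul} we construct $\Psi$ by Koszul duality. In Section~\ref{S:perverse} we prove (a) and (b).

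If $p>0$, let $\fo$ be the ring of Witt vectors of $k$ and let $\KK$ be its field of fractions. If $p=0$, put $\fo=\KK=k$. Tilting modules lift to $\fo$, and $\cE$ commutes with change of coefficients on them. We use the same symbol for a module and its lift.

Each $S^j$ has a good filtration. For $\GL(V)\times\GL(W)$ this follows from the Cauchy formula, and for $p\neq2$ good filtrations are preserved by restriction to special orthogonal and symplectic groups \cite{vdK}. Hence for tilting modules $U,U'$ we have
\begin{equation}\label{E:vanishing}
\Ext^i_{\sG_0}(U,U'\otimes S^j)=0\qquad(i>0).
\end{equation}
It follows that $\Hom_{\sG_0}(U,U'\otimes S^j)$, formed over $\fo$, is free and commutes with base change to $k$ and $\KK$.

Finally, let $T\subset H$ be a maximal torus with its standard characters $\varepsilon_i$, and put
\[
\Sigma=\{\pm\varepsilon_i\}\cup\{\pm\varepsilon_i\pm\varepsilon_j\mid i\neq j\}.
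\]
The roots of $H$, and the restrictions to $T$ of the roots of $G$, all lie in $\Sigma$. Since $p\neq2$, equivariant cohomology for any Levi subgroup of $H$ containing $T$ injects into $T$-equivariant cohomology.

\section{Parity Complexes}\label{S:parity}

\subsection{Orbits and stabilizers}\label{SS:orbits}
Given a lattice $L$, consider the algebra, possibly without unit, of all $u\in\End(\cO^{N-1})$ with $(u\oplus0)L\subset L$. It contains $t^r\End(\cO^{N-1})$ for large $r$. In the linear case the stabilizer of $L$ consists of the invertible elements $1+u$. It is therefore connected, and by Wedderburn's theorem its reductive quotient is a product of general linear groups. In the orthogonal case the algebra is stable under taking adjoints, and the stabilizer is the identity component of the group of isometries of the form $1+u$. Its reductive quotient is a product of general linear, special orthogonal and symplectic groups. As $p\neq 2$, in both cases the ring
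\[
C_\OO=H^\bullet_{H(\cO)}(\OO;k)
\]
is concentrated in even degrees, with $C_\OO^0=k$.

Thus the theory of \cite[Section 2]{JMW} applies. A parity complex on one orbit is a sum of shifted constant sheaves. Up to shift, each orbit closure is the support of at most one indecomposable parity complex, and there are no other indecomposables. An indecomposable parity complex restricts on an open union of orbits to an indecomposable one or to zero. If $i$ is the inclusion of a closed orbit and $j$ that of its complement, then for parity complexes $\cF,\cF'$ the sequence
\begin{equation}\label{E:JMW}
0\to\Hom^\bullet(i^*\cF,i^!\cF')\to\Hom^\bullet(\cF,\cF')\to\Hom^\bullet(j^*\cF,j^*\cF')\to0
\end{equation}
is exact.

Choose Borel subgroups $B_H\supset T$ of $H$ and $B_G$ of $G$. Recall the classical fact, which underlies the Gelfand--Tsetlin branching rule, that $H$ has an open orbit $\Omega$ on $H/B_H\times G/B_G$ and acts freely on it. Fix $g_0\in G$ with $(B_H,g_0B_G)\in\Omega$. Given $\nu=(\mu,\lambda)$, view $\mu$ and $\lambda$ as cocharacters and choose them in their Weyl group orbits so that
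\begin{equation}\label{E:dominant}
t^\mu B_H(\cO)t^{-\mu}\subset H(\cO),\qquad t^{-\lambda}B_G(\cO)t^\lambda\subset G(\cO).
\end{equation}

\begin{lem}\label{L:orbits}
The orbit $\OO_\nu$ contains $t^\mu gt^\lambda L_0$ for every $g\in G(\cO)$ with $g(0)=g_0$. If $\nu'\leq\nu$ in the dominance order of $\sG_0$, then $\OO_{\nu'}\subset\overline{\OO}_\nu$.
\end{lem}

\begin{proof}
In characteristic zero, the support of the convolution of two intersection complexes is the image of the twisted product of the two Schubert varieties. Indeed, its generic stalk is the intersection cohomology of a generic fibre. This gives the second claim, and shows that $\overline\OO_\nu$ is the closure of $H(\cO)t^\mu G(\cO)t^\lambda L_0$.

The map $B_H\times B_G\to G$, $(b,b')\mapsto bg_0b'$, is an open embedding. So each $g\in G(\cO)$ with $g(0)\in B_Hg_0B_G$ lies in $B_H(\cO)g_0B_G(\cO)$. By \eqref{E:dominant} the corresponding points $t^\mu gt^\lambda L_0$ all lie in one orbit. That orbit is dense in $\overline\OO_\nu$, so it is $\OO_\nu$.
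\end{proof}

\subsection{A lemma on generic fibres}
Parity vanishing will be reduced to the following statement about flag varieties.

\begin{lem}\label{L:kirwan}
Let $Y$ be a smooth projective $H$-variety. Assume that $T$ has finitely many fixed points on $Y$ and that all tangent weights at these points lie in $\Sigma$. If $f:Y\to H/B_H\times G/B_G$ is equivariant, then the fibres of $f$ over $\Omega$ have no odd cohomology.
\end{lem}

\begin{proof}
Since $\Omega\cong H$ is affine, its complement is a divisor. This divisor is ample, because otherwise it would be pulled back from a smaller flag variety and $\Omega$ would contain a complete curve. Linearize the associated line bundle so that its canonical section is invariant. As $\Omega$ is a dense orbit, that section generates the ring of invariants. Hence the stable and semistable loci are both equal to $\Omega$. Tensor a large power of the pullback of this bundle with an ample linearized bundle on $Y$. By \cite[Theorem 2.1]{Re} we then have $Y^{ss}=f^{-1}(\Omega)$. So the cohomology of a fibre is $H^\bullet_H(Y^{ss})$.

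The Bia{\l}ynicki-Birula decomposition paves $Y$ by affine spaces, so $H_H^\bullet(Y)$ is even. It therefore suffices to show that $H_H^\bullet(Y)\to H_H^\bullet(Y^{ss})$ is surjective.

The unstable locus is stratified by smooth subvarieties $Y_\beta$ indexed by rational cocharacters $\beta$ of $T$ \cite[Sections 12 and 13]{K}. We may take the strata to be connected. Then $H_H^\bullet(Y_\beta)=H^\bullet_{H_\beta}(Z^{ss})$, where $H_\beta$ is the centralizer of $\beta$ and $Z^{ss}$ is open in a component $Z$ of the fixed locus of $\beta$. Along $Z^{ss}$, the weights of $\beta$ on the normal bundle of $Y_\beta$ are nonzero. By the Gysin sequences, surjectivity follows once we know that the Euler class of each normal bundle is not a zero divisor. We check this with coefficients in $k$, following \cite[Section 13]{AB}.

Let $T_\beta$ be the identity component of the common kernel of those characters in $\Sigma$ which vanish on $\beta$. It acts trivially on $Z$, since it acts trivially on the tangent space to $Z$ at a $T$-fixed point. By the shape of $\Sigma$, the character lattice of $T_\beta$ has a basis $\eta_1,\eta_2,\dotsc$ such that each $\varepsilon_i$ restricts to $0$ or to some $\pm\eta_r$. The weights of $T_\beta$ on the normal bundle are nonzero restrictions of elements of $\Sigma$. So they have the form $\pm\eta_r$, $\pm2\eta_r$ or $\pm\eta_r\pm\eta_s$ with $r\neq s$, and they remain nonzero over $k$. Now
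\[
H_{H_\beta}^\bullet(Z^{ss})\subset H_T^\bullet(Z^{ss})\cong k[\eta_1,\eta_2,\dotsc]\otimes H^\bullet_{T/T_\beta}(Z^{ss}).
\]
Modulo positive degrees in the second factor, the Euler class is the product of these weights. This is a nonzero polynomial, so the Euler class is not a zero divisor.
\end{proof}

\subsection{Parity of convolutions}

\begin{prop}\label{P:parity}
The complex $\cE(T(\nu))$ is even or odd. Its support is $\overline\OO_\nu$, and its restriction to $\OO_\nu$ is $k_{\OO_\nu}[\dim\OO_\nu]$.
\end{prop}

\begin{proof}
The characteristic is good for $H$ and $G$. So under the Satake equivalence their indecomposable tilting modules correspond to indecomposable parity complexes \cite{MR}. These are summands of shifted direct images of constant sheaves on equivariant Bott--Samelson varieties \cite[Section 4.1]{JMW}. Hence $\cE(T(\nu))$ is a summand of a shift of $\pi_*k_Y$, where $\pi:Y\to\Gr$ is the twisted product of such a variety for $H$ with one for $G$.

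The variety $Y$ is an iterated bundle of flag varieties. It is smooth and projective, and both $H(\cO)$ and loop rotation act on it. The torus $T$ has finitely many fixed points on $Y$, with tangent weights in $\Sigma$. Since $\pi_*k_Y$ is self-dual up to an even shift, for the first claim it suffices to show that each fibre $Y_x$ has no odd cohomology.

By Lemma~\ref{L:orbits} we may take $x=t^\mu g_0t^\lambda L_0$, for an arbitrary pair $(\mu,\lambda)$ satisfying \eqref{E:dominant}. Let $\gamma$ be loop rotation conjugated by $t^\mu$. It is the product of loop rotation and a cocharacter of $T$, so it acts on $Y$. It fixes $x$, and the set of points of $\Gr$ which it contracts to $x$ is the affine space
\[
\mathbb{A}_x=\{t^\mu gt^\lambda L_0\mid g\in G(\cO),\ g(0)=g_0\}.
\]
By Lemma~\ref{L:orbits} this space lies in the orbit of $x$. So the cohomology sheaves of $\pi_*k_Y$ are constant along it, and $H_c^\bullet(\pi^{-1}\mathbb{A}_x)$ is an even shift of $H^\bullet(Y_x)$. On the other hand, $\pi^{-1}\mathbb{A}_x$ is the set of points of $Y$ which $\gamma$ contracts into $Y_x^\gamma$. The Bia{\l}ynicki-Birula decomposition of $Y$ filters it by affine space bundles over open and closed subsets of $Y_x^\gamma$. It is thus enough to show that $Y_x^\gamma$ has no odd cohomology.

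The component of $\Gr^\gamma$ through $x$ is $t^\mu Gt^\lambda L_0\cong G/P$, where $P\supset B_G$ is parabolic. Let $Y_1$ be its preimage in $Y^\gamma$, a smooth projective variety. The subgroup $t^\mu B_Ht^{-\mu}$ of $H(\cO)$ commutes with $\gamma$. Through it $B_H$ acts on $Y_1$, compatibly with its usual action on $G/P$. Now consider
\[
H\times^{B_H}\bigl(Y_1\times_{G/P}G/B_G\bigr)\longrightarrow H/B_H\times G/B_G .
\]
This map satisfies the hypotheses of Lemma~\ref{L:kirwan}, and its fibre over $(B_H,g_0B_G)$ is $Y_x^\gamma$. The first claim follows.

By universal coefficients, the stalks of $\cE(T(\nu))$ over $\fo$ are therefore free. So the stalks have the same dimensions over $k$ and over $\KK$. Over $\KK$ the module $T(\nu)$ is the sum of the simple module of highest weight $\nu$ and simple modules of smaller highest weights. The remaining claims now follow from Theorem~\ref{T:zero}(b) and Lemma~\ref{L:orbits}.
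\end{proof}

\subsection{Equivariant cohomology}
In this subsection and the next, the coefficients are any of $\fo$, $k$ and $\KK$. Put $R=H_T^\bullet(\mathrm{pt})$ and $h(\cF)=H_T^\bullet(\Gr,\cF)$. By \cite[Section 2]{YZ}, on each of the two Satake categories $T$-equivariant cohomology is isomorphic, as a tensor functor, to $A\mapsto A\otimes R$.

As in \emph{loc.\ cit.}, the tensor structure can be described by identifying each Grassmannian with the polynomial loop group of a maximal compact subgroup. This turns twisted products into ordinary products, equivariantly for the compact part of $T$. The K\"unneth formula then gives
\begin{equation}\label{E:kunneth}
h(A\star\cF\star B)\cong A\otimes h(\cF)\otimes B,\qquad\text{and so}\qquad h(\cE(U))\cong U\otimes R .
\end{equation}
For a morphism $f$ of any degree, $h(A\star f\star B)$ is $1\otimes h(f)\otimes1$ up to a Koszul sign. This sign is constant when $A$ is indecomposable, and it will play no role.

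\begin{lem}\label{L:faithful}
Over $k$ or $\KK$, the functor $h$ is injective on $\Hom^\bullet(\cE(U),\cE(U'))$ for all tilting modules $U,U'$.
\end{lem}

\begin{proof}
Convolution with a module is adjoint to convolution with its dual, and tilting modules are closed under duals and tensor products. By \eqref{E:kunneth} we may therefore assume that $U$ is trivial.

Let $i$ be the inclusion of $L_0$ and put $\cF=\cE(U')$. The space in question is $H^\bullet_H(i^!\cF)$. It injects into $H_T^\bullet(i^!\cF)$, which is free over $R$ by Proposition~\ref{P:parity}. Iwahori orbits in $\Gr$ are representations of $T$ with weights in $\Sigma$. So the $T$-fixed points are isolated, and the stabilizer in $T$ of any other point lies in the kernel of an element of $\Sigma$. The elements of $\Sigma$ are nonzero in $R$. After they are inverted, the localization theorem shows that $H_T^\bullet(i^!\cF)\to h(\cF)$ is the inclusion of a summand. Hence this map is injective.
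\end{proof}

\subsection{The odd generators}
The module $W$ is minuscule, and $\cE(W)$ is the constant perverse sheaf on a smooth variety $Q\subset\Gr$. In the linear case $Q=\mathbb{P}^{N-1}$ is the space of lattices containing $L_0$ with colength one. In the orthogonal case $Q$ is the quadric of isotropic lines in $\C^N$. Likewise $\cE(V)$ is the constant perverse sheaf on the hyperplane section $Q'\subset Q$ where the last coordinate vanishes. It is smooth and connected. Restriction and the Gysin map give
\[
\alpha\in\Hom^1(\cE(W),\cE(V)),\qquad\beta\in\Hom^1(\cE(V),\cE(W)).
\]
The determinant bundle restricts on $Q$ to $\cO_Q(-1)$ in the linear case and to $\cO_Q(-2)$ in the orthogonal case. Since $Q'$ is cut out by an $H$-invariant section of $\cO_Q(1)$, we have
\begin{equation}\label{E:gysin}
\alpha\beta=w,\qquad\beta\alpha=w .
\end{equation}

Put $\xi=(h(\alpha),h(\beta))$. In the linear case this is a point of $M\otimes R$. In the orthogonal case we may arrange the same, as follows. Work over $\fo$. The adjoint $h(\alpha)^\dagger$ is obtained from $1\otimes h(\alpha)\otimes 1$ by composing with the forms and their inverses, which are maps of modules. By \eqref{E:kunneth} it is thus the image of an element of $\Hom^1(\cE(V),\cE(W))=H^0(Q';\fo)\beta=\fo\beta$. So $h(\alpha)^\dagger=u\,h(\beta)$ for some $u\in\fo$. As $h(\alpha)$ is nonzero over $k$, the scalar $u$ is a unit. We rescale the form on $V$ so that $u=1$.

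\begin{lem}\label{L:xi}
Let $U,U'$ be tilting modules.
\begin{itemize}
\item[(a)] Over $k$ or $\KK$, evaluation at $\xi$ is an injective map
\[
\Hom_{\sG_0}(U,U'\otimes S)\to\Hom(U,U')\otimes R.
\]
\item[(b)] On $h(\cE(U))=U\otimes R$ we have $h(w)=\kappa(\xi)$.
\end{itemize}
\end{lem}

\begin{proof}
For (a) we extend scalars to an algebraic closure, and show that the $\sG_0$-orbits of the specializations of $\xi$ are dense in $M$.

Let $(a,b)\in M$ be such that $ab$ has distinct nonzero eigenvalues. Then $W=bV\oplus\ker a$. Choose an eigenbasis of $V$, and use its image under $b$ as a basis of $bV$. In these bases the matrices of $a$ and $b$ depend only on the eigenvalues. In the orthogonal case the eigenbasis can be taken to be hyperbolic, the decomposition of $W$ is orthogonal, and the form on $bV$ is also determined by the eigenvalues. Thus the spectrum of $ab$ determines $(a,b)$ up to $\GL(V)\times\GL(W)$ in the linear case, and up to isometries of $V$ and $W$ in the orthogonal case.

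By \eqref{E:gysin}, the eigenvalues of $h(\alpha)h(\beta)$ are the weights of $\cO_Q(1)$ at the $T$-fixed points of $Q'$. These are the $-\varepsilon_i$ in the linear case and the $\pm\varepsilon_i$ in the orthogonal case. Every spectrum as above therefore occurs for some specialization of $\xi$. This proves density in the linear case. In the orthogonal case it proves density for the full isometry group. That suffices, because $\sG_0$ has index two in it and $M$ is irreducible.

For (b), the pullback of the determinant bundle to a twisted product is the product of the determinant bundles of the factors. So $h(w)$ is a natural endomorphism of the functor $U\mapsto U\otimes R$ which satisfies the Leibniz rule on tensor products. The same is true of $\kappa(\xi)$. By \eqref{E:gysin} they agree on $V$ and $W$, and hence on their duals. Over $\KK$ these modules generate all others under tensor products, sums and summands, so (b) holds over $\KK$. It then holds over $\fo$, and finally over $k$.
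\end{proof}

\subsection{Morphisms between parity complexes}

\begin{thm}\label{T:parity}
For tilting modules $U,U'$ over $k$ there are isomorphisms
\[
\Hom_{\sG_0}(U,U'\otimes S^j)\cong\Hom^j(\cE(U),\cE(U'))
\]
which respect composition and take $\kappa$ to $w$. Every parity complex is isomorphic to a finite sum $\bigoplus_i\cE(U^i)[-i]$ with each $U^i$ tilting.
\end{thm}

\begin{proof}
Both sides map to $\Hom(U,U')\otimes R$, by evaluation at $\xi$ and by $h$ respectively. Both maps respect composition, and over a field both are injective by Lemmas~\ref{L:faithful} and~\ref{L:xi}. In view of Lemma~\ref{L:xi}(b), it suffices for the first claim to show that the two images coincide. We may assume that $U$ and $U'$ are indecomposable.

First work over $\KK$. By complete reducibility, every equivariant family of degree $j$ is the composite of the family $u\mapsto u\otimes x^{\otimes j}$ with a module map $U\otimes M^{\otimes j}\to U'$. So it is a linear combination of composites of module maps and of families of the form $1\otimes a$ and $1\otimes b$. By \eqref{E:kunneth}, the value of each of these at $\xi$ lies in the image of $h$. Thus the first image is contained in the second. They are equal by Theorem~\ref{T:zero}(a).

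Next work over $\fo$. The left side is free and commutes with base change by \eqref{E:vanishing}. The same holds for the right side by universal coefficients, since by Proposition~\ref{P:parity} and \eqref{E:JMW} the space $\Hom^\bullet(\cE(U),\cE(U'))$ over $k$ lives in degrees of one parity. The two maps into the free $\fo$-module $\Hom(U,U')\otimes R$ remain injective over $k$, so their images are saturated. Two saturated submodules with the same span over $\KK$ are equal. Reducing to $k$ proves the first claim.

In particular, $\Hom^0(\cE(T(\nu)),\cE(T(\nu)))$ is a local ring. By Proposition~\ref{P:parity}, $\cE(T(\nu))$ is then the indecomposable parity complex attached to $\OO_\nu$. This proves the second claim.
\end{proof}

\section{Koszul Duality}\label{S:koszul}
We now construct $\Psi$. This is a case of the duality of \cite{P}. We give the argument because $\sG_0$ need not be linearly reductive.

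\subsection{Curved modules}
A \emph{curved module} is a pair $X=(U\otimes S,d)$. Here $U=\bigoplus_iU^i$ is a graded rational $\sG_0$-module which is bounded below, and $d$ is an equivariant $S$-linear map of degree one with $d^2=\kappa$. As before, equivariant $S$-linear maps between two curved modules form a complex $\Hom^\bullet(X,X')$.

Write $f_j$ for the component of a map $f$ which takes $U$ into $U'\otimes S^j$. Then $\overline X=(U,d_0)$ is a complex of $\sG_0$-modules. A closed map $f$ of degree zero is a \emph{weak equivalence} if $f_0$ is a quasi-isomorphism. We call $X$ \emph{tilting} if $U$ is a finite dimensional tilting module, and \emph{injective} if $U$ is injective. By Theorem~\ref{T:parity} we may identify $\cD$ with the homotopy category of tilting curved modules.

\begin{lem}\label{L:weak}
Let $f:X\to X'$ be a weak equivalence.
\begin{itemize}
\item[(a)] If $Y$ is injective, then $\Hom^\bullet(X',Y)\to\Hom^\bullet(X,Y)$ is a quasi-isomorphism.
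\item[(b)] If $Y$ is tilting, and each of $X,X'$ is tilting or injective, then $\Hom^\bullet(Y,X)\to\Hom^\bullet(Y,X')$ is a quasi-isomorphism.
\end{itemize}
\end{lem}

\begin{proof}
The complex $\Hom^\bullet(X,Y)$ has a complete filtration with quotients $\Hom^\bullet_{\sG_0}(\overline X,\overline Y\otimes S^j)$, for $j\geq0$. So it suffices to check each claim on these quotients. For (a), the complex $\overline Y\otimes S^j$ is a bounded below complex of injectives. For (b), use \eqref{E:vanishing}.
\end{proof}

\subsection{An adjoint pair}
For a graded $\sG$-module $E$, let $\rho$ be the operator on $E\otimes S$ given on $E^i$ by the family $x\mapsto(-1)^ix_E$. It satisfies $\rho^2=\kappa$ and anticommutes with $\sG$-module maps of odd degree. So
\[
\Phi(E,\partial)=(E\otimes S,\ \partial+\rho)
\]
defines a dg functor from bounded below complexes of $\sG$-modules to curved modules.

Restriction from $\sG$ to $\sG_0$ has the right adjoint
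\[
\Coind U=\Hom_{\Dist\sG_0}(\Dist\sG,U).
\]
By the PBW theorem, $\Coind U$ has a natural finite decreasing filtration by $\sG_0$-modules with quotients $\Lambda^rM^*\otimes U$. In particular, injective $\sG$-modules are injective over $\sG_0$.

For a curved module $X$ with graded pieces $X^i=\bigoplus_jU^{i-j}\otimes S^j$, put $(\Psi X)^i=\Coind X^i$. Evaluation at $1$ extends to an $S$-linear map $e:\Psi X\otimes S\to X$. By adjunction there is a unique $\sG$-module map $\partial$ of degree one on $\Psi X$ such that
\[
e(\partial+\rho)=de .
\]
Applying this twice gives $e(\partial^2+\kappa)=\kappa e$. Hence $e\partial^2=0$, and so $\partial^2=0$. Thus $\Psi X$ is a complex of $\sG$-modules and $e:\Phi\Psi X\to X$ is closed. The map $g\mapsto e\circ\Phi(g)$ is an isomorphism of complexes
\begin{equation}\label{E:adjunction}
\Hom_\sG^\bullet(E,\Psi X)\cong\Hom^\bullet(\Phi E,X).
\end{equation}
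This makes $\Psi$ a dg functor, right adjoint to $\Phi$.

\begin{lem}\label{L:koszul}
The map $e$ is a weak equivalence. That is, $e_0:\Psi X\to\overline X$ is a quasi-isomorphism of complexes of $\sG_0$-modules.
\end{lem}

\begin{proof}
Let $x_s$ and $x_s^*$ be dual bases of $M$ and $M^*$. For $\varphi\in(\Psi X)^i$ and $u\in\Dist\sG$ we have
\[
(\partial\varphi)(u)=d(\varphi(u))-(-1)^i\sum_sx_s^*\,\varphi(x_su).
\]
Filter $\Psi X$ by giving $\Lambda^rM^*\otimes U\otimes S^j$ the weight $r+j$. The formula shows that $\partial$ does not lower weights. The associated graded complex is the tensor product of $\overline X$ with the Koszul complex $\Lambda M^*\otimes S$. The latter is exact in positive weights and equals $k$ in weight zero. The filtration is finite in each degree, so the lemma follows.
\end{proof}

\subsection{The derived category}
If $X$ is tilting, then $\Psi X$ has finite dimensional total cohomology by Lemma~\ref{L:koszul}. Every $\sG$-module is a union of finite dimensional submodules, so $D^b(\Rep\sG)$ is the full subcategory of such complexes in the bounded below derived category. We obtain a triangulated functor $\Psi:\cD\to D^b(\Rep\sG)$.

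\begin{prop}\label{P:equivalence}
The functor $\Psi:\cD\to D^b(\Rep\sG)$ is an equivalence.
\end{prop}

\begin{proof}
Let $X,Y$ be tilting and let $\iota:\Psi Y\to I$ be an injective resolution. By Lemmas~\ref{L:weak}(a) and~\ref{L:koszul} there is a closed map $f:Y\to\Phi I$ with $fe$ homotopic to $\Phi(\iota)$. It is a weak equivalence. So $\Psi f:\Psi Y\to\Psi\Phi I$ is a quasi-isomorphism, and its target is a complex of injectives. Under \eqref{E:adjunction}, the resulting map
\[
\Hom^\bullet(X,Y)\to\Hom_\sG^\bullet(\Psi X,\Psi\Phi I)\cong\Hom^\bullet(\Phi\Psi X,\Phi I)
\]
is $g\mapsto fge$. It is a quasi-isomorphism by Lemma~\ref{L:weak}. Hence $\Psi$ is fully faithful.

Now let $I$ be an injective resolution of an object of $D^b(\Rep\sG)$, and let $d_I$ be the differential of $\Phi I$. Choose a bounded complex $(U,d_0)$ of tilting modules and a quasi-isomorphism $f_0:U\to I$ over $\sG_0$. We extend $d_0$ and $f_0$ inductively.

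Suppose that $d=d_0+\dotsb+d_{j-1}$ and $f=f_0+\dotsb+f_{j-1}$ are such that $d^2-\kappa$ and $d_If-fd$ have no components of $S$-degree less than $j$. Let $\sigma$ and $\tau$ be their components of $S$-degree $j$. We have the identities
\[
[d,d^2-\kappa]=0,\qquad d_I(d_If-fd)+(d_If-fd)d=-f(d^2-\kappa).
\]
They say that $(\sigma,\tau)$ is a cycle in the cone of
\[
f_0\circ-:\Hom^\bullet_{\sG_0}(U,U\otimes S^j)\to\Hom^\bullet_{\sG_0}(U,I\otimes S^j).
\]
This cone is exact by \eqref{E:vanishing}. Writing $[d_0,-]$ for the differentials of the two complexes, we can thus find $d_j$ and $f_j$ with
\[
[d_0,d_j]=-\sigma,\qquad[d_0,f_j]-f_0d_j=-\tau .
\]
Adding them to $d$ and $f$ completes the inductive step. They vanish for large $j$ for degree reasons.

We obtain a tilting curved module $X$ and a weak equivalence $X\to\Phi I$. By Lemma~\ref{L:koszul}, both $\Psi X\to\Psi\Phi I$ and the unit $I\to\Psi\Phi I$ are quasi-isomorphisms. Hence $\Psi$ is essentially surjective.
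\end{proof}

\section{Perverse Objects}\label{S:perverse}

\subsection{Minimal objects}
Call a curved parity complex \emph{minimal} if no component of $d$ between indecomposable summands is invertible. Every object of $\cD$ or $\cD(Z)$ is isomorphic to a minimal one. Indeed, let $s$ be the inverse of an invertible component, extended by zero. Then $s^2=0$ and $sds=s$. As $d^2$ is central, $ds+sd$ is a closed idempotent. Its image is nonzero and contractible, and can be discarded.

\begin{lem}\label{L:oneorbit}
Let $Y,Y'\in\cD(\OO)$ and let $r$ be an integer.
\begin{itemize}
\item[(a)] If $\OO$ is not admissible, then $Y\cong0$.
\item[(b)] If $\cH^i(Y)=0$ for $i>r$ and $\cH^i(Y')=0$ for $i\leq r$, then $\Hom(Y,Y')=0$.
\item[(c)] Suppose $\OO$ is admissible. If $\cH^i(Y)=0$ for $i<r$, then $\Hom(k_\OO[-r],Y)=\cH^r(Y)$. If $\cH^i(Y)=0$ for $i>r$, then $\Hom(Y,k_\OO[-r])=\cH^r(Y)^*$.
\end{itemize}
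\end{lem}

\begin{proof}
We may assume the objects are minimal. Then $Y=\bigoplus_i\cH^i(Y)\otimes k_\OO[-i]$, and $d$ is a matrix with entries in $C_\OO^{\geq2}$. The entries of $d^2$ lie in $C_\OO^{\geq4}$, which gives (a). Parts (b) and (c) hold because $C_\OO$ has no negative degrees and $d$ strictly lowers the index $i$.
\end{proof}

Repeated use of \eqref{E:JMW} gives the complex $\Hom^\bullet(X,X')$ a finite filtration with quotients $\Hom^\bullet(j_\OO^*X,j_\OO^!X')$. Writing $\cD^{\geq1}=\cD^{\geq0}[-1]$, we deduce from (b) that
\begin{equation}\label{E:orthogonal}
\Hom(\cD^{\leq0},\cD^{\geq1})=0 .
\end{equation}

\subsection{Supports and weights}
For closed $Z$ we regard $\cD(Z)$ as a full subcategory of $\cD$, closed under isomorphisms.

\begin{lem}\label{L:support}
Let $Z$ be a closed finite union of orbits and let $X\in\cD$.
\begin{itemize}
\item[(a)] We have $X\in\cD(Z)$ if and only if $\OO_\nu\subset Z$ for every dominant weight $\nu$ of $H^\bullet(\Psi X)$.
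\item[(b)] If $X\in\cD(Z)$ and $\OO=\OO_\nu$ is open in $Z$, then $\cH^{i-\dim\OO}(j_\OO^*X)$ is isomorphic to the weight space $H^i(\Psi X)_\nu$.
\end{itemize}
\end{lem}

\begin{proof}
Take $X$ minimal and write $\overline X=(U,d_0)$. By Lemma~\ref{L:koszul} we have $H^\bullet(\Psi X)=H^\bullet(\overline X)$. If $\nu$ is a maximal weight of $U$, then $d_0$ vanishes on $U_\nu$, because a noninvertible endomorphism of $T(\nu)$ kills its highest weight space. So $U$ and its cohomology have the same maximal weights, with the same multiplicities in each degree. Part (a) now follows from Proposition~\ref{P:parity} and Lemma~\ref{L:orbits}.

In (b), no weight of $U$ is greater than $\nu$. Only the summands $T(\nu)$ contribute to the stalk on $\OO$. The stalk of $\cE(T(\nu))$ there is $k$, in degree $-\dim\OO$, and all its noninvertible homogeneous endomorphisms act on this stalk as zero. So both spaces have dimension equal to the multiplicity of $T(\nu)$ in $U^i$.
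\end{proof}

\subsection{Standard objects}
The next construction is a curved version of the extension by zero in \cite{AR}.

\begin{lem}\label{L:standard}
Let $\OO$ be admissible. There are objects $\Delta_\OO,\nabla_\OO\in\cD(\overline\OO)$ which restrict to $k_\OO[\dim\OO]$ on $\OO$, and satisfy $j_{\OO'}^*\Delta_\OO\cong0$ and $j_{\OO'}^!\nabla_\OO\cong0$ for all $\OO'\neq\OO$.
\end{lem}

\begin{proof}
Start with $(k_\OO[\dim\OO],0)\in\cD(\OO)$, and add the other orbits of $\overline\OO$ one at a time in order of decreasing dimension. At each step we have an object $(\cF,d)$ on the complement of a closed orbit, whose inclusion we call $i$.

By Theorem~\ref{T:parity} and Section~\ref{SS:orbits}, $\cF$ extends to a parity complex $\cF'$. By \eqref{E:JMW}, $d$ extends to a map $d'$. Put $\cF''=i_*i^*\cF'$ and $d''=i_*i^*d'$, and let $\eta:\cF'\to\cF''$ be the unit. By \eqref{E:JMW} again, $d'^2-w=\theta\eta$ for some $\theta\in\Hom^2(\cF'',\cF')$. On $\cF'\oplus\cF''[-1]$ consider
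\[
D=\begin{pmatrix}d'&-\theta\\ \eta&-d''\end{pmatrix},\qquad
D^2-w=\begin{pmatrix}0&\theta d''-d'\theta\\ 0&d''^2-w-\eta\theta\end{pmatrix}.
\]
Here we have used $\eta d'=d''\eta$. The two remaining entries vanish after composing with $\eta$ on the right. That operation is injective on $\Hom^\bullet(\cF'',\cF')$ by \eqref{E:JMW}, and on $\Hom^\bullet(\cF'',\cF'')$ by adjunction. Hence $D^2=w$.

The new object extends $(\cF,d)$. Its image under $i^*$ is contractible, with homotopy $(i^*\eta)^{-1}$. This constructs $\Delta_\OO$. For $\nabla_\OO$, reverse the arrows and use the counit $i_*i^!\cF'\to\cF'$.
\end{proof}

The filtration of $\Hom^\bullet$ by orbits now gives, for all $X\in\cD$,
\begin{equation}\label{E:standard}
\begin{aligned}
\Hom(\Delta_\OO,X)&=\Hom(k_\OO[\dim\OO],j_\OO^!X),\\
\Hom(X,\nabla_\OO)&=\Hom(j_\OO^*X,k_\OO[\dim\OO]).
\end{aligned}
\end{equation}

\subsection{Proof of the main theorem}
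By Proposition~\ref{P:equivalence}, it remains to prove parts (a) and (b) of Theorem~\ref{T:main}. Let $(D^{\leq0},D^{\geq0})$ be the standard $t$-structure, transported to $\cD$ by $\Psi$. By Lemma~\ref{L:support}(a), its truncation functors preserve $\cD(Z)$ for closed $Z$.

We claim that at every orbit $\OO$, objects of $D^{\leq0}$ satisfy the stalk condition defining $\cD^{\leq0}$, and objects of $D^{\geq0}$ satisfy the costalk condition defining $\cD^{\geq0}$. We argue by induction on $\dim\OO$. By Lemma~\ref{L:oneorbit}(a) we may assume that $\OO$ is admissible.

For objects of $\cD(\overline\OO)$ the claim holds at $\OO$ by Lemma~\ref{L:support}(b), and at the other orbits of $\overline\OO$ by induction. So the truncation $\tau^{\geq1}\Delta_\OO$ lies in $\cD^{\geq1}$. Since $\Delta_\OO\in\cD^{\leq0}$, the map $\Delta_\OO\to\tau^{\geq1}\Delta_\OO$ is zero by \eqref{E:orthogonal}. Therefore $\Delta_\OO\in D^{\leq0}$.

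Now let $X$ be any object of $D^{\geq0}$. Then $\Hom(\Delta_\OO[r],X)=0$ for all $r>0$. By \eqref{E:standard} and Lemma~\ref{L:oneorbit}(c), this implies the costalk condition at $\OO$. The stalk condition follows in the same way using $\nabla_\OO$. This proves the claim.

We have shown that $D^{\leq0}\subset\cD^{\leq0}$ and $D^{\geq0}\subset\cD^{\geq0}$. Conversely, by \eqref{E:orthogonal} an object of $\cD^{\leq0}$ is left orthogonal to $D^{\geq1}$, and so lies in $D^{\leq0}$. Similarly $\cD^{\geq0}\subset D^{\geq0}$. This proves (a).

For (b), let $\OO=\OO_\nu$ be admissible. By Lemma~\ref{L:support}(b), the $\nu$-weight space of the module $H^0(\Psi\Delta_\OO)$ is one dimensional. Let $\operatorname{IC}_\OO$ correspond to the unique composition factor having the weight $\nu$. By Lemma~\ref{L:support} it lies in $\cD(\overline\OO)$ and restricts to $k_\OO[\dim\OO]$. In particular, different orbits give nonisomorphic simple objects.

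Conversely, let $X$ be a simple perverse object. Let $Z$ be the closure of the union of the orbits $\OO_\nu$, over the dominant weights $\nu$ of $\Psi X$. Choose $\OO=\OO_\nu$ open in $Z$. Then $\nu$ is a weight of $\Psi X$, so $\cH^{-\dim\OO}(j_\OO^!X)=\cH^{-\dim\OO}(j_\OO^*X)\neq0$. Hence $\OO$ is admissible and $\Hom(\Delta_\OO,X)\neq0$. Thus $\Psi X$ is a quotient of $H^0(\Psi\Delta_\OO)$, and $X\cong\operatorname{IC}_\OO$.

Finally, the vanishing in (b) needs proof only for an admissible orbit $\OO'$ in the boundary of $\OO$. By \eqref{E:standard} and Lemma~\ref{L:oneorbit}(c), its failure would give a nonzero map $\Delta_{\OO'}\to\operatorname{IC}_\OO$ or $\operatorname{IC}_\OO\to\nabla_{\OO'}$. Either would force $\operatorname{IC}_\OO\in\cD(\overline{\OO'})$, which is false. This completes the proof of Theorem~\ref{T:main}.\qed

\subsection{Characters}
For $X\in\cD$ put $\ch X=\sum_i(-1)^i\ch H^i(\Psi X)$ and
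\[
\chi_\OO(X)=\sum_i(-1)^{i+\dim\OO}\dim\cH^i(j_\OO^*X).
\]

\begin{cor}\label{C:characters}
There are virtual characters $E_\OO$ of $\sG_0$, indexed by the orbits and independent of $p$, such that
\[
\ch X=\sum_{\OO\text{ admissible}}\chi_\OO(X)\,E_\OO
\]
for every $X\in\cD$. In particular, the irreducible characters of $\sG$ are determined by the stalks of the objects $\operatorname{IC}_\OO$.
\end{cor}

\begin{proof}
Send a tilting module $U$ to the function whose value at $\OO$ is $(-1)^{\dim\OO}$ times the Euler characteristic of the stalk of $\cE(U)$ there. By Proposition~\ref{P:parity} this defines a unitriangular, hence bijective, map from virtual characters to finitely supported integer valued functions on orbits. It does not depend on $p$, since the stalks are free over $\fo$. Let $E_\OO$ correspond to the indicator function of $\OO$. By Lemma~\ref{L:koszul} the map takes $\ch X$ to the function $\OO\mapsto\chi_\OO(X)$. This function vanishes on orbits which are not admissible.
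\end{proof}

\subsection{The Schur superalgebra}
In characteristic zero no homotopies are needed, and the main theorem takes an elementary form. As in Section~\ref{SS:supergroups}, the parity of a module is fixed by its weights.

\begin{cor}\label{C:schur}
Suppose $p=0$. Then $\Rep\sG$ is equivalent to the category of pairs $(\cF,d)$, where $\cF$ is a semisimple equivariant perverse sheaf on $\Gr$ and $d:\cF\to\cF[1]$ satisfies $d^2=w$. The morphisms are the maps of perverse sheaves commuting with $d$.

In the linear case, the finite dimensional modules for $S(N-1|N,r)$ correspond to the pairs in which $\cF$ is a sum of intersection complexes of orbits $\OO_{(\mu,\lambda)}$, with $\mu$ and $\lambda$ partitions of total size $r$.
\end{cor}

\begin{proof}
As $\sG_0$-modules are completely reducible, a minimal object has $d_0=0$. So it corresponds to a module exactly when $U$ is concentrated in degree zero, that is, when $\cF$ is perverse. There are no morphisms of degree $-1$ between perverse sheaves. This proves the first statement. By the presentation in \cite[Theorem 2.3.1]{EK}, a module factors through $S(N-1|N,r)$ exactly when all its weights have nonnegative entries with sum $r$. This gives the second.
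\end{proof}

In any characteristic other than two, and for any $m<N$ and $n\leq N$, we have $S(m|n,r)=e\,S(N-1|N,r)\,e$, where $e$ is a sum of weight idempotents. Applying Theorem~\ref{T:main} to the module $S(N-1|N,r)e$, we see that every Schur superalgebra $S(m|n,r)$ is the opposite of the endomorphism algebra of a perverse curved parity complex.

\end{document}
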